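\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}
\usepackage{times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{example}[theorem]{Example}
\newtheorem{warning}[theorem]{Warning}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Disk}{\mathsf{Disk}_2^{\mathrm{BU}(1)}}

\begin{document}

\title{Disk Algebra Structures on Landweber Exact Spectra}
\author{Claude}
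\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Landweber exact ring spectrum with countable coefficients is a framed $\E_2$-ring whenever it is smooth over the moduli of formal groups. Topological Hochschild homology relative to any such ring therefore has a circle action. Neither the conclusion nor the smoothness hypothesis can be relaxed: there are smooth examples that are not $\E_3$, regular examples that are not $\E_2$, and Landweber exact ring spectra with no $\E_1$-structure at all.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

To use a ring spectrum $R$ as a base for trace methods, one needs a circle action on the relative Hochschild homology $\THH(-/R)$. Devalapurkar, Hahn, Lawson, Senger and Wilson explain in \cite{dhlsw} that such an action comes from a $\Disk$-algebra structure on $R$, also called a \emph{framed} $\E_2$-structure. They build these structures on $\BP$, on forms of $\BP\langle n\rangle$, on $X(n)$, and on spherical polynomial rings. Each of these rings was already known to be $\E_2$, for reasons special to it.

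The general source of complex oriented ring spectra is Landweber's exact functor theorem, which provides only a multiplication up to homotopy. We ask how much structure these rings carry in general, and in particular which of them can serve as bases. Call a Landweber exact ring spectrum $R$ \emph{smooth} if $R_*$ is countable and $\MU_*R$ is a filtered colimit of smooth $\MU_*$-algebras. This holds if $R_*$ is a localization of a smooth $\Z$-algebra in which every sequence $(p,v_1,\dots,v_h)$ is regular with regular quotient (Proposition \ref{prop:criterion}).

\begin{theorem}[Theorem \ref{thm:main}, Theorem \ref{thm:notE3}, Corollary \ref{cor:regular}, Theorem \ref{thm:notE1}]
\leavevmode
\begin{enumerate}
\item Every smooth Landweber exact ring spectrum admits the structure of a $\Disk$-algebra.
\item At every prime there is a form of the Johnson--Wilson spectrum $E(2)$ that is smooth but admits no $\E_3$-structure.
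\item Let $A$ be a regular ring, flat and of finite type over $\Z_{(p)}$. The Landweber exact ring spectrum $E(1)\otimes A$ admits an $\E_2$-structure if and only if $A$ is smooth over $\Z_{(p)}$.
\item At every odd prime there is a finitely generated torsion-free $\Z_{(p)}$-algebra $A$ such that $E(1)\otimes A$ admits no $\E_1$-structure.
\end{enumerate}
\end{theorem}

Throughout, a structure on a ring spectrum is required to refine its given homotopy multiplication. Part (1) covers every form of $E(n)$ and the K3 spectra of finite height (Example \ref{ex:smooth}). By (1) and (2), the largest $k$ for which all smooth Landweber exact ring spectra are $\E_k$ is exactly $2$. We know of no earlier example of the phenomenon in (4).

\begin{remark}
Quotients of even commutative ring spectra by regular sequences are $\E_1$ \cite{angeltveit}. More commutativity has been available in special cases, such as Morava $E$-theory \cite{gh}, $\BP$ \cite{bm,cm}, and suitable forms of $\BP\langle n\rangle$ \cite{ln,hw}. Lawson and Senger bound the commutativity of $\BP$ from above \cite{lawson,senger}. We do not determine the maximal commutativity of $\BP$ or of $\BP\langle n\rangle$ here.
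\end{remark}

\begin{remark}
Chadwick--Mandell \cite{cm} obtain an $\E_2$-structure on $\BP$ by lifting an idempotent of $\MU_{(p)}$, and \cite[\S4]{dhlsw} makes such lifts equivariant by a parity argument. We use both ideas. A general $R$ is a homotopy retract of $\MU\otimes R$, but lifting that idempotent runs into a $\lim^1$ problem. The new step is to lift it only on compact algebras, with no compatibility between the lifts.

The obstruction in (2) is closure under power operations inside Morava $E$-theory, in the spirit of \cite{ln}. The obstructions in (3) and (4) come from B\"okstedt's periodicity class. Its relation to lifting problems over the sphere appears in \cite{mathew}; see also \cite{petrov} for related obstructions on projective varieties, and \cite{svw} for ramification in $\E_\infty$-rings. The ring in (4) is modeled on the non-liftable Artin algebra of Koblitz described in \cite[\S3]{bo}.
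\end{remark}

\section{Smooth Formal Groups}

\subsection{Definitions}
A \emph{ring spectrum} is a commutative monoid in the homotopy category of spectra. It is \emph{even} if its odd homotopy groups vanish. All graded rings are concentrated in even degrees, and $L=\MU_*$.

We use the following facts from \cite[\S2.1]{hs}. A Landweber exact graded $L$-algebra $R_*$ determines a ring spectrum $R$ with $R_*X=R_*\otimes_L\MU_*X$, functorially and uniquely up to isomorphism. Even Landweber exact spectra are closed under tensor products, and there are no nonzero phantom maps between them.

\begin{definition}
Let $L\to R_*$ classify a graded formal group law $F$. Put
\[
\Gamma(F)=\MU_*\MU\otimes_LR_*=R_*[b_1,b_2,\dots],
\]
and regard it as an $L$-algebra through the unit not used in the tensor product. We call $F$ \emph{smooth} if $R_*$ is countable and every map to $\Gamma(F)$ from a finitely presented graded $L$-algebra factors through a smooth graded $L$-algebra.
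\end{definition}

In this case $\Gamma(F)$ is flat over $L$. Thus $R_*$ is Landweber exact, and the associated ring spectrum $R$, which we also call smooth, has $\MU_*R=\Gamma(F)$. Call a graded $L$-algebra \emph{standard} if it is \'etale over a polynomial ring $L[x_1,\dots,x_r]$ on homogeneous generators of arbitrary even degrees.

\begin{lemma}\label{lem:standard}
If $R$ is smooth, then $\MU_*R$ is a sequential colimit of standard $L$-algebras.
\end{lemma}

\begin{proof}
Since $\MU_*R$ is countable, it is a sequential colimit of smooth graded algebras. It therefore suffices to show that a smooth graded algebra $B$ is a retract of a standard one.

Write $B=P/I$ with $P=L[x_1,\dots,x_r]$, and let $N=I/I^2$. Choose a graded retraction $\rho\colon B\otimes_P\Omega_{P/L}\to N$. Put $C=\mathrm{Sym}_B(N)$, and map $P$ to $C$ by $x_i\mapsto x_i+\rho(dx_i)$. The algebra $C$ is smooth of relative dimension $r$, and $C\otimes_P\Omega_{P/L}\to\Omega_{C/L}$ is an isomorphism modulo $NC$. By Nakayama's lemma it becomes surjective, hence bijective, after inverting some $s\equiv1$ mod $NC$ of degree zero. So $C[1/s]$ is \'etale over $P$, and it retracts onto $B$.
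\end{proof}

\subsection{A criterion}
Let $v_1,v_2,\dots\in L_{(p)}$ be the Hazewinkel generators.

\begin{proposition}\label{prop:criterion}
Let $R_*$ be a localization, at a set of homogeneous elements, of a smooth graded $\Z$-algebra. Suppose that for every prime $p$ and every $h\ge0$, the sequence $(p,v_1,\dots,v_h)$ is regular on $R_*$ and the quotient is regular or zero. Then $F$ is smooth.
\end{proposition}

\begin{proof}
Let $L_m\subset L$ be the polynomial subring generated in degrees at most $2m$, and let $B_m=R_*[b_1,\dots,b_m]$. Conjugating $F$ by $x+b_1x^2+\cdots$ gives a map $L_m\to B_m$, and $\Gamma(F)=\operatorname{colim}_mB_m\otimes_{L_m}L$. The smooth locus of a finitely presented graded algebra is open and homogeneous. It is therefore enough to show that $\operatorname{Spec}B_m\to\operatorname{Spec}L_m$ is surjective on tangent spaces at every geometric point.

Let $G$ be the formal group law at the image point. The $b$-directions span the subspace $W$ of infinitesimal strict coordinate changes of $G$. Choose polynomial generators $a_l\in L_{2l}$. The change $x\mapsto x+\varepsilon x^{l+1}$ fixes $a_1,\dots,a_{l-1}$, and it moves $a_l$ unless $l+1$ is a power of the characteristic. This settles characteristic zero.

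In characteristic $p$, the hypothesis forces $G$ to have some finite height $h$. We claim that $W$ is the common kernel of the $dv_j$ with $j\le h$ and $v_j\in(L_m)_{(p)}$. It lies in that kernel because $v_j$ is invariant modulo $(p,v_1,\dots,v_{j-1})$. To count dimensions we may move $G$ in its orbit and assume that it is $p$-typical. Choose generators of $L_{(p)}$ so that $a_{p^j-1}=v_j$ and the other $a_l$ vanish on $p$-typical laws. The change $x\mapsto x+_G\varepsilon x^{p^i}$ fixes those other $a_l$, fixes $v_j$ for $j<h+i$, and moves $v_{h+i}$ by $\pm\varepsilon v_h^{p^i}$ \cite[\S4.3]{ravenel}. Together with the changes in the previous paragraph, these give enough independent vectors to prove the claim.

It remains to see that $dv_1,\dots,dv_h$ are independent at a point of $\operatorname{Spec}R_*/p$ of height $h$. The first $h-1$ are independent by hypothesis. At such a point, the derivation $y\mapsto\frac{|y|}{2}y$ vanishes on $v_1,\dots,v_{h-1}$ and is nonzero on $v_h$.
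\end{proof}

\begin{example}\label{ex:smooth}
A \emph{form of $E(n)$} is given by a $p$-typical law over $\Z_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}]$ in which the $v_m$ for $m>n$ take arbitrary values of the correct degrees. Every form is smooth.

Next, consider an affine scheme that is smooth over the moduli stack of primitively polarized K3 surfaces of degree $2d$. Assume that $2d$ is invertible and that all fibers of positive characteristic have finite height. The height strata are then smooth of the expected codimension \cite{vdgk,ogus}. So the K3 spectrum \cite{szymik} attached to the formal Brauer group is smooth.
\end{example}

\section{Lifting Ring Maps}

In this section we show that ring maps out of a standard algebra can be made framed. We identify $\Disk$-algebras with homotopy fixed points for the action of $S^1$ on $\E_2$-rings \cite[\S2.1]{dhlsw}. Every $\E_\infty$-ring is such an algebra.

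\subsection{Polynomial algebras}
For integers $d_1,\dots,d_r$ there is an $\mathbb N^r$-graded $\E_\infty$-$\MU$-algebra
\[
P=\MU[x_1,\dots,x_r],\qquad |x_i|=2d_i,
\]
obtained from the grading on periodic bordism; see \cite[\S2]{hw}. Let
\[
X=\Sigma^{-2}\mathbb{CP}^\infty\oplus\bigoplus_iS^{2d_i},
\]
pointed by the bottom cell of the first summand. The orientation and the classes $x_i$ define a pointed map $X\to P$. The next lemma combines the cell structures used for $\MU$ in \cite{cm} and for $\mathbb S[x]$ in \cite{rot}.

\begin{lemma}\label{lem:cells}
Let $T$ be an even $\E_2$-ring. Every pointed map $X\to T$ extends to an $\E_2$-map $P\to T$. The odd homotopy groups of $\Map_{\E_2}(P,T)$ vanish at every base point.
\end{lemma}

\begin{proof}
We show that $P$ is obtained from the free $\E_2$-ring on the pointed spectrum $X$ by attaching even $\E_2$-cells. Shearing is an $\E_2$-monoidal automorphism of graded spectra which preserves the parity of cells \cite[\S3.2]{dhlsw}. After shearing, we may assume that $P$ is a connective graded $\E_2$-ring with
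\[
H_*(P;\Z)=\Z[b_1,b_2,\dots,x_1,\dots,x_r],\qquad |x_i|=0.
\]

The $\E_2$-homology of $P$ is the double desuspension of the reduced two-fold bar construction on $\Z\otimes P$. The two bar spectral sequences collapse, giving first an exterior algebra and then, additively, the divided power algebra on the classes $\sigma^2b_i$ and $\sigma^2x_i$. The $\E_2$-homology of the free ring is spanned by these same classes. So the relative $\E_2$-homology is free and concentrated in even degrees.

Now argue by induction on total weight and, within each weight, on degree. By the Hurewicz theorem for $\E_2$-homology (see \cite[\S3]{bm} and \cite[\S11]{gkrw}), the first nonzero relative homotopy group agrees with the first nonzero relative $\E_2$-homology group. Attaching cells along a basis removes that group from the relative homology and leaves the others unchanged. This gives the claimed cell structure.

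An $\E_2$-map to $T$ extends over a cell of dimension $2k$ because $\pi_{2k-1}T=0$, and the space of extensions is equivalent to $\Omega^{\infty+2k}T$. The spectrum $X$ also has only even cells. Hence $\Map_{\E_2}(P,T)$ is the limit of a tower of spaces with even homotopy whose maps are surjective on homotopy groups. Both claims follow.
\end{proof}

\subsection{\'Etale extensions}
Every standard $L$-algebra $C_*$, \'etale over $P_*$, is the homotopy ring of an $\E_\infty$-$P$-algebra $C$, by the graded \'etale rigidity theorem of \cite{hp}. We need a mapping property against $\E_2$-rings; see \cite{li} for related statements.

\begin{lemma}\label{lem:etale}
Let $g\colon P\to T$ be a map of even $\E_2$-rings. The fiber of $\Map_{\E_2}(C,T)\to\Map_{\E_2}(P,T)$ over $g$ is equivalent to the set of graded $P_*$-algebra maps $C_*\to T_*$.
\end{lemma}

\begin{proof}
We reduce to the case of an extension that is flat and \'etale on $\pi_0$. In that case the extensions of a map to any $\E_2$-ring form a discrete space, given by the extensions on $\pi_0$ \cite[\S7.5]{ha}.

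Let $\mathbb S[u^{\pm1}]$ be the graded $\E_2$-ring with $u$ in degree $2$ and weight $1$, and write $Y^\sharp=Y\otimes\mathbb S[u^{\pm1}]$. The weight zero part of $Y^\sharp$ is $Y$. So the fiber in question is a retract of the corresponding fiber $\Phi$ for graded maps out of $P^\sharp\to C^\sharp$ into $T^\sharp$.

Let $U$ be the functor that forgets the grading. The cobar resolution for $U$ gives
\[
\Map^{\mathrm{gr}}_{\E_2}(Y^\sharp,T^\sharp)\simeq\operatorname{Tot}\Map_{\E_2}\bigl(UY^\sharp,\,UT^\sharp\otimes\Sigma^\infty_+\Z^\bullet\bigr).
\]
The map $UP^\sharp\to UC^\sharp$ is flat, and on $\pi_0$ it is the \'etale map $P_*\to C_*$. Therefore $\Phi$ is the totalization of the cosimplicial set $\operatorname{Hom}_{P_*}(C_*,T_*[\Z^\bullet])$, which is the set of graded maps. The retraction is compatible with passage to homotopy groups, so the lemma follows.
\end{proof}

\begin{proposition}\label{prop:lift}
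Let $C$ be as above, and let $T$ be an even Landweber exact $\Disk$-algebra. Every map of ring spectra $f\colon C\to T$ is homotopic to a map of $\Disk$-algebras.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:cells} there is an $\E_2$-map $g\colon P\to T$ that agrees with $f$ on $X$. Then $f$ and $g$ have the same restriction to $\MU$ and the same effect on $P_*$. By Lemma \ref{lem:etale}, $g$ extends to an $\E_2$-map $C\to T$ with the same effect on homotopy groups as $f$. Since $C_*Y=C_*\otimes_L\MU_*Y$ for every spectrum $Y$, the difference $f-g$ is phantom, and hence null.

The two lemmas also show that $\Map_{\E_2}(C,T)$ has no odd homotopy groups. As in \cite[\S4]{dhlsw}, the obstructions to making $g$ a homotopy fixed point for $S^1$ lie in the groups
\[
H^{2k}\bigl(\mathbb{CP}^\infty;\pi_{2k-1}\Map_{\E_2}(C,T)\bigr)=0.\qedhere
\]
\end{proof}

\section{Retracts}

\subsection{Locally liftable idempotents}
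The category of $\Disk$-algebras is compactly generated by free algebras on spheres. Its compact objects have countable homotopy groups, and filtered colimits are computed on underlying spectra.

\begin{proposition}\label{prop:telescope}
Let $T$ be a $\Disk$-algebra, and let $R$ be an even Landweber exact ring spectrum with $R_*$ countable. Let $s\colon R\to T$ and $r\colon T\to R$ be maps of ring spectra with $rs\simeq\mathrm{id}$, and put $e=sr$. Suppose that, for every map of $\Disk$-algebras $\iota\colon K\to T$ with $K$ compact, $e\iota$ is homotopic to a map of $\Disk$-algebras. Then $R$ admits a $\Disk$-algebra structure.
\end{proposition}

\begin{proof}
We construct compact algebras $K_n$ and maps of $\Disk$-algebras
\[
\iota_n\colon K_n\to T,\qquad j_n\colon K_n\to K_{n+1}
\]
such that $\iota_{n+1}j_n\simeq e\iota_n$ as maps of spectra. Begin with $K_0=\mathbb S$. Given $\iota_n$, choose a map of $\Disk$-algebras $g_n\colon K_n\to T$ homotopic to $e\iota_n$. Since $T$ is a filtered colimit of compact algebras, $g_n$ factors as $\iota_{n+1}j_n$ with $K_{n+1}$ compact. By going far enough in the colimit, we can also arrange that:
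\begin{enumerate}[(a)]
\item a prescribed class of $\pi_*T$ is in the image of $\iota_{n+1}$;
\item a prescribed class in the kernel of $(g_n)_*$ is killed by $j_n$.
\end{enumerate}

The maps $r\iota_n\colon K_n\to R$ are compatible up to homotopy, because $re\simeq r$. They therefore extend to a map of spectra
\[
\phi\colon K_\infty=\operatorname{colim}K_n\longrightarrow R.
\]
Use (a) once for each class $s(x)$ with $x\in R_*$. This makes $\phi$ surjective on homotopy groups. If $y\in\pi_*K_n$ has $r\iota_n(y)=0$, then for every $m\ge n$ the image of $y$ in $\pi_*K_m$ is killed by $r\iota_m$, and hence by $g_m$. Each $K_n$ contributes countably many such classes, so we can schedule a use of (b) for every one of them. Then $\phi$ is an equivalence.

Finally, $\phi$ is unital, and its failure to be multiplicative is a map $K_\infty\otimes K_\infty\to R$ that vanishes on each $K_n\otimes K_n$. This is a phantom map between even Landweber exact spectra, so it is null.
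\end{proof}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Every smooth Landweber exact ring spectrum $R$ admits the structure of a $\Disk$-algebra. For any such structure, every complex orientation of $R$ is represented by a map of $\Disk$-algebras $\MU\to R$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:standard}, write $\MU_*R$ as the colimit of a sequence of standard $L$-algebras, and realize these by $\E_\infty$-$\MU$-algebras $C_i$. The transition maps are induced by maps of ring spectra $C_i\to C_{i+1}$ under $\MU$. By Proposition \ref{prop:lift} we may take these to be maps of $\Disk$-algebras. Their colimit $T$ is a complex oriented $\Disk$-algebra with $T_*\cong\MU_*R$ as $L$-algebras. Since this algebra is flat over $L$, we have $T\simeq\MU\otimes R$ as ring spectra.

The unit of $\MU$ and an orientation of $R$ exhibit $R$ as a retract of the ring spectrum $T$. Let $e$ be the resulting idempotent. A map $\iota\colon K\to T$ from a compact algebra factors through some $C_i$. By Proposition \ref{prop:lift}, the composite $C_i\to T\xrightarrow{e}T$ is homotopic to a map of $\Disk$-algebras, and hence so is $e\iota$. Now apply Proposition \ref{prop:telescope}. The last statement is Proposition \ref{prop:lift} with $C=\MU$.
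\end{proof}

\begin{corollary}
Let $R$ be a smooth Landweber exact ring spectrum, with a structure provided by Theorem \ref{thm:main}. For every $R$-linear category $\mathcal D$, the spectrum $\THH(\mathcal D/R)$ carries an action of $S^1$.
\end{corollary}

\begin{proof}
Combine the theorem with \cite[\S2.3]{dhlsw}.
\end{proof}

\begin{warning}
The construction involves infinitely many choices. We make no claim that the structure is unique or functorial in $R$.
\end{warning}

\section{Forms of Johnson--Wilson Theory}

In this section $R$ is a form of $E(2)$. Thus $R_*=\Z_{(p)}[v_1,v_2^{\pm1}]$, and the formal group law $G$ is specified by elements $v_m=g_m\in R_{2p^m-2}$ for $m\ge3$. We also write $g_2=v_2$.

\subsection{Review of power operations}
Let $E$ be the Morava $E$-theory of a formal group of height $2$ over $\overline{\F}_p$, with its $\E_\infty$-structure \cite{gh}. The following is familiar; compare \cite[\S5]{bhls}.

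\begin{lemma}\label{lem:mapE}
If $R$ is an $\E_3$-ring, there is an $\E_3$-map $R\to E$. The induced maps $R_*/p\to E_*/p$ and $R_*/(p,v_1)\to E_*/(p,v_1)$ are injective.
\end{lemma}

\begin{proof}
The sequence $(p,v_1)$ is regular on $R_*E$. By Lazard's classification of formal groups, the quotient is a nonzero ind-\'etale algebra over $E_*/(p,v_1)=\overline{\F}_p[u^{\pm1}]$. Localize $R\otimes E$ at a maximal ideal of the degree zero part of this quotient, and then localize at $K(2)$. The result is an $\E_3$-$E$-algebra whose unit is an equivalence modulo $(p,v_1)$, and so is an equivalence. This gives the map. It sends $v_2$ to a unit and $v_1$, modulo $p$, to a unit multiple of the deformation parameter. The injectivity statements follow.
\end{proof}

Give $E$ the orientation coming from $R$. Let $z\in E^{2p-2}(B\Sigma_p)$ be the Euler class of the reduced permutation representation. The quotient $S$ of $E^*(B\Sigma_p)$ by the transfer ideal is a quotient of $E_*[[z]]$ in which
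\[
S/zS\cong E_*/p\cong zS/z^2S.
\]
The total power operation, normalized by the Thom isomorphism, is a ring map $\mathcal P\colon E_*\to S$. Define $Q\colon E_*\to E_*/p$ by
\[
\mathcal P(x)\equiv x^p+zQ(x)\pmod{z^2}.
\]
Since $\mathcal P$ is a ring map, the values of $Q$ on $R_*$ are given by universal formulas in $Q(v_1)$ and $Q(v_2)$.

\begin{lemma}\label{lem:closed}
The operation $Q$ carries $R_*$ into $R_*/p$.
\end{lemma}

\begin{proof}
Let $Z=\mathrm{Conf}_p(\mathbb R^3)/\Sigma_p$. The map $Z\to B\Sigma_p$ is an isomorphism on mod $p$ homology through degree $2p-2$, and $Z$ has no mod $p$ homology above that degree \cite{cohen}. So $R^*(Z)=R^*(B\Sigma_p)/z^2$, and similarly for $E$. The restriction of the total power operation to $Z$ is defined for oriented $\E_3$-rings, and it is natural for the map $R\to E$.
\end{proof}

The law $\mathcal P^*G$ is the quotient of $G$ by its universal subgroup of order $p$ \cite{ando,ahs}. This quotient also has a model given by universal formulas. Lubin's norm, followed by $p$-typification, produces a $p$-typical law $G^N$ and an isogeny
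\[
N\colon G\to G^N,\qquad N'(0)=z,\qquad N(x)\equiv x^p\pmod z,
\]
with coefficients in $\BP_*[[z]]$. The generators of $G^N$ have the form $v_m^p+zq_m$ modulo $z^2$, with $q_m\in\BP_*/p$ of degree $2p^{m+1}-2$.

We claim that
\begin{equation}\label{eq:q}
q_m=v_{m+1}+(\text{a polynomial in }v_1,\dots,v_m).
\end{equation}
Let $c$ be the coefficient of $v_{m+1}$ in $q_m$. Reduce the identity $N\circ[p]_G=[p]_{G^N}\circ N$ modulo $p$, $z^2$, $v_{m+1}^2$ and all the other $v_i$. The two sides become $zv_{m+1}x^{p^{m+1}}$ and $czv_{m+1}x^{p^{m+1}}$, so $c=1$.

The laws $G^N$ and $\mathcal P^*G$ differ by a strict isomorphism that is the identity modulo $z$. It is classified by elements $t_i\equiv z\tau_i$ mod $z^2$, with $\tau_i\in E_*/p$. Let $J_{m,i}\in\BP_*$ be the derivative of $\eta_R(v_m)$ with respect to $t_i$ at $t=0$. Then $J_{m,m}=p$ and $J_{m,m-1}\equiv-v_1^{p^{m-1}}$ mod $p$ \cite[\S4.3]{ravenel}. Taking the coefficient of $z$ in $\mathcal P(v_m)$ gives $Q(v_1)=q_1$ and, for $m\ge2$,
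\begin{equation}\label{eq:tau}
v_1^{p^m}\tau_{m-1}=q_m-Q(g_m)+\sum_{i<m-1}J_{m,i}^{\,p}\,\tau_i\quad\text{in }E_*/p.
\end{equation}

\subsection{Main result}

\begin{theorem}\label{thm:notE3}
At every prime there is a form of $E(2)$ that admits no $\E_3$-structure.
\end{theorem}

\begin{proof}
Suppose that $R$ is $\E_3$, and put $a=Q(v_2)$. By Lemma \ref{lem:closed}, $a$ lies in the countable set $R_*/p$, which does not depend on the $g_m$.

We show by induction on $m$ that $\tau_{m-1}$ lies in $R_*/p$ and is determined by $a,g_3,\dots,g_{m+1}$. By the inductive hypothesis and \eqref{eq:q}, the right side of \eqref{eq:tau} is the sum of $g_{m+1}$ and an element of $R_*/p$ determined by $a,g_3,\dots,g_m$. It is divisible by $v_1^{p^m}$ in $E_*/p$, and hence in $R_*/p$ by Lemma \ref{lem:mapE}. This completes the induction. It also shows that \emph{the class of $g_{m+1}$ modulo $(p,v_1)$ is determined by $a,g_3,\dots,g_m$}.

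Now enumerate the possible values of $a$ as $a_1,a_2,\dots$, and choose the $g_m$ inductively. Take $g_m=0$ for $m$ odd. For $m=2k+2$, both $0$ and $v_2^{(p^m-1)/(p^2-1)}$ are permitted values of $g_m$, and they differ modulo $(p,v_1)$. Given the earlier choices, at most one of them is compatible with $a=a_k$. Choose one that is not. For the resulting form, no value of $a$ is possible.
\end{proof}

\section{Coefficients That Are Not Smooth}

For a torsion-free $\Z_{(p)}$-algebra $A$, let $E(1)\otimes A$ denote the Landweber exact ring spectrum obtained by base change along $E(1)_*\to A[v_1^{\pm1}]$. Let $\ell$ be the $p$-complete connective Adams summand, an $\E_\infty$-ring with $\ell_*=\Z_p[v_1]$. Hochschild homology will always have coefficients in a commutative $\F_p$-algebra, so it is unchanged by $p$-completing the ring.

\subsection{A splitting}

\begin{lemma}\label{lem:split}
Let $k\in\{1,2\}$, and suppose that $E(1)\otimes A$ admits an $\E_k$-structure. For every commutative $A/p$-algebra $M$ there is an equivalence
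\[
\THH(A/\ell;M)\simeq\HH(A/\Z;M)\otimes_M\THH(\Z_p/\ell;M)
\]
of $\E_{k-1}$-$M$-algebras under $\THH(\Z_p/\ell;M)$. In particular, the map from $\THH(\Z_p/\ell;M)$ to $\THH(A/\ell;M)$ is split injective.
\end{lemma}

\begin{proof}
Write $K=E(1)^\wedge_p$. The ring $\pi_*(E(1)\otimes K)/p$ is ind-\'etale over $\F_p[v_1^{\pm1}]$. Let $\mathfrak m$ be the kernel of the map $\pi_0(E(1)\otimes K)\to\F_p$ given by multiplication. In the $\E_k$-$K$-algebra $(E(1)\otimes A)\otimes K$, invert the complement of $\mathfrak m$. The Ore condition holds because the homotopy ring is commutative. Then $p$-complete and take the connective cover. The result is an $\E_k$-$\ell$-algebra $A'$ with $\pi_*A'=A^\wedge_p[v_1]$, so that $A^\wedge_p\simeq A'\otimes_\ell\Z_p$.

It follows that there is an equivalence of augmented $\E_k$-$M$-algebras
\[
A^\wedge_p\otimes_\ell M\simeq(A'\otimes_\ell M)\otimes_M(\Z_p\otimes_\ell M).
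\]
The first factor is the discrete ring $A\otimes_\Z M$. The bar constructions of these three augmented algebras are the three terms in the statement. The augmentation of $\HH(A/\Z;M)$ gives the splitting.
\end{proof}

We recall B\"okstedt's calculations \cite{bokstedt}. One has $\THH_*(\F_p)=\F_p[\mu]$ with $|\mu|=2$, and there is a class $\mu_1\in\THH_{2p}(\Z;\F_p)$ mapping to $\mu^p$. We will use that
\begin{equation}\label{eq:mu}
\mu^p\ne0\quad\text{in }\THH_{2p}(\F_p/\ell).
\end{equation}
Indeed, $\pi_*(\F_p\otimes_\ell\F_p)$ is exterior on the images of the generators of the dual Steenrod algebra in degrees $1$ and $2p-1$. Its bar spectral sequence is concentrated in even degrees and collapses. The class $\mu$ is the suspension of the first generator, and by Steinberger's calculation of Dyer--Lashof operations \cite[Chapter III]{bmms}, $\mu^p$ is the suspension of the second, up to a unit.

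We write $\mathbb L_A$ for the cotangent complex of $A$ over $\Z$. The map $\THH\to\HH$ is an isomorphism in degrees at most $2$. So, for any commutative $A$-algebra $M$, the Hochschild--Kostant--Rosenberg filtration gives a natural exact sequence
\begin{equation}\label{eq:hkr}
\Omega^2_A\otimes_AM\longrightarrow\THH_2(A;M)\longrightarrow\pi_1(\mathbb L_A\otimes_AM)\longrightarrow0.
\end{equation}

\begin{lemma}\label{lem:u}
Let $\mathfrak m\subset A$ be a maximal ideal with finite residue field $\kappa$ of characteristic $p$. If $p\in\mathfrak m^2$, then $\mu\in\THH_2(\kappa)$ lifts to a class $u\in\THH_2(A;\kappa)$.
\end{lemma}

\begin{proof}
We have $\THH_2(\kappa)=\pi_1\mathbb L_\kappa$, generated by the class of the relation $p$. In the exact sequence
\[
\pi_1(\mathbb L_A\otimes_A\kappa)\to\pi_1\mathbb L_\kappa\to\mathfrak m/\mathfrak m^2,
\]
this class maps to $p=0$. Now use \eqref{eq:hkr}.
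\end{proof}

\subsection{Ramified coefficients}

\begin{theorem}\label{thm:notE2}
Let $A$ be a torsion-free $\Z_{(p)}$-algebra with a maximal ideal as in Lemma \ref{lem:u}, so that $p\in\mathfrak m^2$. Then $E(1)\otimes A$ admits no $\E_2$-structure.
\end{theorem}

\begin{proof}
Suppose that it does, and apply Lemma \ref{lem:split} with $M=\kappa$. The groups $\THH_i(\Z_p/\ell;\kappa)$ vanish for $0<i<2p$. Every class of $\THH_2(A/\ell;\kappa)$ therefore comes from the subring
\[
\HH_*(A/\Z;\kappa)=\operatorname{Tor}^{A\otimes\kappa}_*(\kappa,\kappa).
\]
This ring has divided powers, so $u^p=0$ in $\THH_*(A/\ell;\kappa)$. But $u^p$ maps to $\mu^p$ in $\THH_*(\kappa/\ell)=\kappa\otimes\THH_*(\F_p/\ell)$, which contradicts \eqref{eq:mu}.
\end{proof}

\begin{corollary}\label{cor:regular}
Let $A$ be a regular ring, flat and of finite type over $\Z_{(p)}$. The following are equivalent:
\begin{enumerate}
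\item $A$ is smooth over $\Z_{(p)}$;
\item $E(1)\otimes A$ admits a $\Disk$-algebra structure;
\item $E(1)\otimes A$ admits an $\E_2$-structure.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition \ref{prop:criterion} and Theorem \ref{thm:main} show that (1) implies (2), and (2) implies (3) by forgetting structure. If (1) fails, then $A/p$ is singular at some maximal ideal $\mathfrak m$. Since $A$ is regular, $p\in\mathfrak m^2$, and Theorem \ref{thm:notE2} applies.
\end{proof}

\subsection{Singular coefficients}
From now on $p$ is odd.

\begin{construction}\label{cons:A}
Let $\mathcal O=\Z_{(p)}[\pi]/(\pi^2-p)$, and let $q=x_1y_1+x_2y_2+x_3y_3$. Define $A$ to be the $\mathcal O$-subalgebra of
\[
\mathcal O[1/p][x_1,x_2,x_3,y_1,y_2,y_3]/(q)
\]
generated by the elements
\[
x_i,\qquad y_i,\qquad\xi_i=x_i^p/\pi,\qquad\eta_i=y_i^p/\pi\qquad(i=1,2,3).
\]
Put $M=A/\pi$, and consider the polynomial with integer coefficients
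\[
\delta=\frac1p\Bigl(q^p-\sum_ix_i^py_i^p\Bigr).
\]
Let $u\in\THH_2(\mathcal O;\F_p)$ be a class provided by Lemma \ref{lem:u}.
\end{construction}

\begin{lemma}\label{lem:delta}
The element $\delta$ is nonzero in $M$, but $\delta u=0$ in $\THH_2(A;M)$.
\end{lemma}

\begin{proof}
Let $e_1,e_2,e_3$ be the basis of $\Z^3$. Grade $A$ by $\Z\times\Z^3$, with $x_i$ in degree $(1,e_i)$ and $y_i$ in degree $(1,-e_i)$. Write $w_i=x_iy_i$, so that $w_3=-w_1-w_2$. The part of $A$ in degree $(2p,0)$ is spanned over $\mathcal O$ by the monomials of degree $p$ in the $w_i$ and the three elements $w_i^p/p$. Written as a polynomial in $w_1$ and $w_2$, each of these has its coefficient of $w_1w_2^{p-1}$ in $\mathcal O$. For
\[
\delta=\bigl((w_1+w_2)^p-w_1^p-w_2^p\bigr)/p
\]
that coefficient is $1$. So $\delta\notin\pi A$.

Present $A$ as the quotient of the polynomial ring $\Z_{(p)}[\pi,x_i,y_i,\xi_i,\eta_i]$ by an ideal $I$, and let $\mathfrak b=I+(\pi)$. The ideal $I$ contains
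\[
f=\pi^2-p,\qquad q,\qquad x_i^p-\pi\xi_i,\qquad y_i^p-\pi\eta_i.
\]
It also contains $h=\delta+\sum\xi_i\eta_i$, because $A$ is torsion-free. Modulo $\mathfrak bI$ we have $q^p\equiv0$ and $x_i^py_i^p\equiv\pi^2\xi_i\eta_i$. Hence $p\delta\equiv-\pi^2\sum\xi_i\eta_i$, and
\[
\delta f=\pi^2\delta-p\delta\equiv\pi^2h\equiv0\pmod{\mathfrak bI}.
\]

The group $\pi_1(\mathbb L_A\otimes_AM)$ is a subgroup of $I/\mathfrak bI$, and the image of $u$ in it is a multiple of $f$. So, by \eqref{eq:hkr}, $\delta u$ comes from $\Omega^2_A\otimes_AM$. Reflection of the circle acts on the outer terms of \eqref{eq:hkr} by $+1$ and $-1$, respectively, so it fixes $\delta u$. On the other hand it sends $u$ to $-u$, since $\Omega^2_{\mathcal O}=0$. As $p$ is odd, $\delta u=0$.
\end{proof}

\begin{theorem}\label{thm:notE1}
For the ring $A$ of Construction \ref{cons:A}, the Landweber exact ring spectrum $E(1)\otimes A$ admits no $\E_1$-structure.
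\end{theorem}

\begin{proof}
We first show that $\mu_1=u^p$ in $\THH_*(\mathcal O;\F_p)$. As in \cite{kn}, map $\mathbb S[t]$ to $\mathcal O$ by $t\mapsto\pi$. Then $\THH(\mathcal O/\mathbb S[t];\F_p)\simeq\THH(\F_p)$, and $\THH_*(\mathbb S[t];\F_p)$ is exterior on a class of degree $1$. This gives a cofiber sequence
\[
\Sigma\THH(\F_p)\to\THH(\mathcal O;\F_p)\to\THH(\F_p).
\]
The second map is thus injective on even homotopy groups, and both $\mu_1$ and $u^p$ map to $\mu^p$.

By Lemma \ref{lem:delta}, the class $\delta\mu_1=\delta u^p$ vanishes in $\THH_{2p}(A;M)$, and therefore in $\THH_{2p}(A/\ell;M)$. However, it is nonzero in
\[
\THH_{2p}(\Z_p/\ell;M)=M\otimes_{\F_p}\THH_{2p}(\Z_p/\ell;\F_p),
\]
by Lemma \ref{lem:delta} and \eqref{eq:mu}. If $E(1)\otimes A$ were an $\E_1$-ring, this would contradict the injectivity in Lemma \ref{lem:split}.
\end{proof}

\end{document}
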